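\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bP}{\mathbf P}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bT}{\mathbf T}
\newcommand{\cT}{\mathcal T}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\dist}[2]{\lVert #1\rVert_{#2}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{t}
\DeclareMathOperator{\Nm}{n}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{The quadratic Zariski problem over number fields}
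\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the quadratic Zariski problem over every number field: stably birational smooth quadrics of the same dimension are birational. We also prove Totaro's conjecture on ruled quadrics over these fields. The main construction is a birational map, valid over any infinite field of characteristic not $2$, between quadrics whose forms differ from multiples of a Pfister form by a form of small dimension. Over a number field, it changes the signature at one real place and preserves the others. We use the local decompositions of the upper motive to show that enough such maps exist.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of the algebraic theory of quadratic forms concerns function fields of quadrics and the rational maps between them. Its methods are well suited to stable birational equivalence, because two smooth quadrics are stably birational exactly when each admits a rational map to the other. They say much less about birational equivalence.

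The basic example is given by the neighbours of a Pfister form, that is, its subforms of more than half its dimension. Their quadrics are all stably birational, although two neighbours of the same dimension need not be similar. Ahmad and Ohm \cite{AO} constructed birational maps between many of them.

The \emph{quadratic Zariski problem} \cite{Ohm} asks whether stably birational quadrics of the same dimension are always birational. Totaro made the related conjecture that an anisotropic quadric with first Witt index greater than $1$ is ruled \cite[Conjecture 3.1]{Tot07}. By a theorem of Karpenko, a quadric with first Witt index $1$ is never ruled; see \cite{Tot07}.

In characteristic not $2$, the birational classification is known for forms of dimension at most $7$, by work of Ahmad--Ohm, Roussey and others \cite{AO,Rou}. Totaro proved his conjecture for forms of odd dimension at most $17$, of even dimension at most $10$, and of dimension $14$ \cite{Tot09}. He also settled both problems for quasilinear forms in characteristic $2$ \cite{Tot08}. Borovoi, Semenov and Zhykhovich studied motives of quadrics over number fields, and recorded that the Zariski problem was open even there \cite{BSZ}.

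In this paper, we settle both problems over all number fields and in all dimensions.

\subsection{Our results}

We write $X_q$ for the projective quadric of a non-degenerate quadratic form $q$, and $\sim$ for birational equivalence over the ground field.

\subsubsection{Quadrics over number fields}

Our main result also compares quadrics of different dimensions.

\begin{mainthm}[=Theorem \ref{thm:main}]\label{A}
Let $X$ and $X'$ be stably birational smooth projective quadrics over a number field, with $\dim X\geq\dim X'\geq1$. Then
\[
X\sim X'\times\bP^{\dim X-\dim X'}.
\]
In particular, if $\dim X=\dim X'$, then $X$ and $X'$ are birational.
\end{mainthm}

Applying this to a subquadric gives Totaro's conjecture in its precise form.

\begin{mainthm}[=Corollary \ref{cor:ruled}]
Let $q$ be an anisotropic form of dimension at least $3$ over a number field, with first Witt index $i$. Then $X_q\sim X_{q_0}\times\bP^{i-1}$ for every subform $q_0\subset q$ of codimension $i-1$.
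\end{mainthm}

\subsubsection{The exchange map}

The proof of Theorem \ref{A} uses two kinds of birational maps. The first compares subforms of small codimension in a multiple of a Pfister form (Corollary \ref{cor:neighbours}); for earlier maps of this kind, see \cite{AO,Rou,Tot09}. The second is our main construction.

\begin{mainthm}[=Theorem \ref{thm:exchange}]\label{C}
Let $F$ be an infinite field of characteristic not $2$. Let $\pi$ be a Pfister form over $F$, and let $a,u\in F^\times$ satisfy $a+u=1$. Let $\sigma$ be a $(\pi,u)$-admissible form (Definition \ref{def:admissible}), and let $\tau\neq0$ be a form with $\sigma\perp-\tau\subset\pi\otimes\qf{1,-a}$. Then, for every form $\psi$, there are decompositions
\[
\pi\otimes(\qf{1,u}\perp\psi)\simeq\sigma\perp\chi,\qquad
\pi\otimes(\qf{1,au}\perp a\psi)\simeq\sigma\perp\chi',
\]
and $X_{\chi\perp\tau}\sim X_{\chi'\perp\tau}$.
\end{mainthm}

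For instance, if $a\neq0,1$ lies in a number field, then the forms
\[
17\qf a\perp6\qf1\perp7\qf{1-a}
\qquad\text{and}\qquad
9\qf a\perp14\qf1\perp7\qf{1-a}
\]
define birational quadrics. For suitable $a$ in a field with three real places, they are anisotropic, have first Witt index $1$, and are not similar (Example \ref{ex:thirty}).

Over a number field, we use Theorem \ref{C} to lower the signature of a form at a single real place, subject to congruence conditions at all places (Proposition \ref{prop:lower}). We then show that these conditions hold whenever two stably birational forms still differ at a real place. For this last step we follow the idea of \cite{BSZ}, which is to compare Rost's decompositions of one motive over the different completions.

\section{Preliminaries}

\subsection{Quadratic forms}

We refer to \cite{Lam,EKM} for the general theory. Throughout, $F$ is an infinite field of characteristic not $2$. Forms and subforms are non-degenerate unless we say otherwise. The polar form $b_q$ is normalised by $b_q(x,x)=q(x)$, and $m\qf a$ denotes the orthogonal sum of $m$ copies of $\qf a$. A \emph{Pfister form} is a tensor product of forms $\qf{1,b}$. We write $I$ for the fundamental ideal of the Witt ring, and discriminants are signed.

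We only consider $X_q$ when $\dim q\geq3$, so that it is geometrically integral. An isotropic quadric is rational. Two quadrics are stably birational if and only if each is isotropic over the function field of the other. In that case they are both isotropic or both anisotropic. The \emph{first Witt index} of an anisotropic form $q$ is its Witt index over $F(X_q)$.

\subsection{Forms over number fields}

Let $F$ be a number field. For a place $v$, let $N_v(q)$ be the dimension of the anisotropic part of $q$ over $F_v$. At a real place, this is the absolute value of the signature. We use weak approximation and the following facts; see \cite{OM} for the first two.

\begin{itemize}
\item[(H1)] (Hasse--Minkowski.) The anisotropic part of $q$ has dimension $\max_vN_v(q)$. A form embeds in another if it does so over every $F_v$.
\item[(H2)] Let $v$ be finite. Then $N_v(q)\leq4$, forms in $I^3F_v$ are hyperbolic, and a form over $F_v$ embeds in any form whose dimension is larger by at least $3$. There is a unique anisotropic form of dimension $4$ over $F_v$, and it is a Pfister form.
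\item[(H3)] (Ono \cite{Ono}.) Two forms which are similar over every $F_v$ are similar over $F$.
\end{itemize}

\begin{lemma}\label{lem:similar}
Let $\varphi$ and $\varphi'$ have the same even dimension and the same discriminant. If $N_v(\varphi)=N_v(\varphi')$ for all $v$, then $\varphi$ and $\varphi'$ are similar.
\end{lemma}

\begin{proof}
The anisotropic parts are similar over each $F_v$. This is clear at infinite places. At finite places it follows from (H2), since binary forms with the same discriminant are similar. Now apply (H3).
\end{proof}

\subsection{Motives of quadrics}

We work with Chow motives with coefficients in $\bZ/2\bZ$, and denote the Tate motives by $\bT(i)$. If $\dim q=n$, then over $\overline F$ the motive $M(X_q)$ is the sum of the $\bT(i)$ for $0\leq i\leq n-2$, where the middle one occurs twice if $n$ is even. We need three results.

\begin{itemize}
\item[(M1)] Direct summands of motives of quadrics decompose into indecomposables uniquely up to isomorphism \cite{CM}. The \emph{upper motive} $U(q)$ is the indecomposable summand of $M(X_q)$ containing $\bT(0)$ over $\overline F$. Stably birational quadrics have isomorphic upper motives \cite{Vis}.
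\item[(M2)] If $q$ has Witt index $j$ and anisotropic part $q_0$, then \cite{Rost}
\[
M(X_q)\simeq M(X_{q_0})(j)\oplus\bigoplus_{0\leq i<j}\bigl(\bT(i)\oplus\bT(n-2-i)\bigr).
\]
\item[(M3)] Let $q_0\perp q_1$ be similar to an anisotropic Pfister form of dimension $\ell\geq2$, and suppose $s=(\dim q_0-\dim q_1)/2>0$. Then \cite{Rost,KM}
\[
M(X_{q_0})\simeq M(X_{q_1})(s)\oplus\bigoplus_{0\leq i<s}R(i),
\]
where the \emph{Rost motive} $R$ is indecomposable and becomes $\bT(0)\oplus\bT(\ell/2-1)$ over $\overline F$.
\end{itemize}

In (M2) and (M3) we allow forms of dimension at most $2$; the motive of an empty quadric is zero.

\section{Similitudes of Pfister forms}

Let $\pi$ be a Pfister form on a vector space $E$ of dimension $\ell$. We write $x\cdot y=b_\pi(x,y)$, and $T^*$ for the adjoint of $T\in\End(E)$. Pfister showed that every non-zero value of $\pi$ is the multiplier of a similitude \cite{Pfi}. In this section, we choose a family of similitudes so that exactly one member takes a general vector to another.

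\subsection{The family}

\begin{proposition}\label{prop:family}
There is a geometrically integral closed subvariety $\cT\subset\End(E)$ with the following properties.
\begin{enumerate}
\item For $T\in\cT$, the operators $\tr(T)=T+T^*$ and $\Nm(T)=T^*T$ are scalars.
\item The variety $\cT$ is stable under $T\mapsto T^*$, and under $T\mapsto\lambda T+\mu$ for all scalars $\lambda,\mu$. In particular, $0\in\cT$.
\item The morphism $\cT\times E\to E\times E$, $(T,x)\mapsto(x,Tx)$, is birational.
\end{enumerate}
\end{proposition}

Properties (2) and (3) imply that for every $g\geq1$ the morphism
\begin{equation}\label{eq:sweep}
\cT^g\times E\longrightarrow E^{g+1},\qquad(T_1,\dots,T_g,x)\longmapsto(x,T_1x,\dots,T_gx)
\end{equation}
is birational. The largest open set over which it is an isomorphism is stable under rescaling the $g+1$ factors separately. This open set therefore meets every cone $\sum c_i\pi(x_i)=0$ with $c_i\in F^\times$.

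\begin{proof}
For $\ell=1$, take $\cT=\End(E)$. For $\ell\geq2$ we argue by induction.

We first attach to a general isotropic line $z\subset E$ a totally isotropic subspace $\Lambda_z\supset z$ of dimension $\ell/2$. It will depend $F$-rationally on $z$ and satisfy two conditions: the $\Lambda_z$ form a family of dimension at most $\ell/2-1$, and $\Lambda_z\oplus\Lambda_{z'}=E$ for a general pair of distinct isotropic lines.

If $\ell=2$, take $\Lambda_z=z$. If $\ell\geq4$, write $\pi=\pi_0\perp b\pi_0$, and let $\cT_0$ be a family for $\pi_0$. It has dimension $\ell/2$. By the observation following \eqref{eq:sweep}, a general isotropic vector $(x,y)$ determines a unique $T\in\cT_0$ with $Tx=y$. Then $\Nm(T)=-1/b$, so the graph of $T$ is totally isotropic, and we take it as $\Lambda_z$. The first condition holds because $\Nm$ is not constant on $\cT_0$. The vectors $(x,y)$ and $(x,-y)$ give the graphs of $T$ and $-T$, which are complementary. Since $X_\pi\times X_\pi$ is geometrically irreducible, the second condition follows.

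Now let $(x,y)\in E\times E$ be general. The plane spanned by $x$ and $y$ contains two isotropic lines $z_\pm$, and these form a general pair. Write
\[
x=x_++x_-,\qquad y=\mu_+x_++\mu_-x_-,\qquad x_\pm\in z_\pm.
\]
Let $\Gamma(x,y)$ act by $\mu_\pm$ on $\Lambda_{z_\pm}$. The definition is symmetric in the two lines, so $\Gamma\colon E\times E\dashrightarrow\End(E)$ is defined over $F$. Let $\cT$ be the closure of its image.

The adjoint of $\Gamma(x,y)$ acts by $\mu_\mp$ on $\Lambda_{z_\pm}$, which gives (1). Property (2) follows from $\Gamma(x,\lambda y+\mu x)=\lambda\Gamma(x,y)+\mu$ and $T^*=\tr(T)-T$. Finally,
\[
\dim\cT\leq2(\ell/2-1)+2=\ell.
\]
Thus the source of the morphism in (3) is integral of dimension at most $2\ell$. As the morphism has the rational section $(x,y)\mapsto(\Gamma(x,y),x)$, it is birational.
\end{proof}

\subsection{Subforms of small codimension}

\begin{corollary}\label{cor:neighbours}
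Assume $\ell\geq2$, and let $\psi$ be a form of dimension at least $2$. There is a variety $B$ such that $X_q\sim B\times\bP^{\ell-1-c}$ for every subform $q\subset\pi\otimes\psi$ of codimension $c<\ell$.
\end{corollary}

\begin{proof}
Write $\psi=\qf{c_0,\dots,c_g}$ and $X=X_{\pi\otimes\psi}$. The strict transform under \eqref{eq:sweep} of the cone over $X$ is $B\times E$, where $B$ is a component of the hypersurface $c_0+\sum c_i\Nm(T_i)=0$ in $\cT^g$. We obtain a birational morphism $f\colon B\times\bP(E)\to X$ which embeds each copy of $\bP(E)$ linearly. Let $X^\circ\subset X$ be a dense open set over which $f$ is an isomorphism. Let $\Lambda\subset X_{F(B)}$ be the image of the generic fibre.

The group $\SO(\pi\otimes\psi)$ acts transitively on $X$, and its $F$-points are Zariski dense. By Kleiman's theorem on general translates \cite{Kle}, it has an $F$-point $\gamma$ such that $\gamma X_q$ meets both $\Lambda$ and $\Lambda\setminus X^\circ$ properly. Then $\gamma X_q\cap\Lambda$ is a linear space of dimension $\ell-1-c$ which meets $X^\circ$. Its closure in $B\times\bP(E)$ is birational to $B\times\bP^{\ell-1-c}$, and maps birationally onto a subvariety of $\gamma X_q$. The dimensions agree, so this subvariety is $\gamma X_q$.
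\end{proof}

\section{The exchange map}

We keep $\pi$, $E$, $\ell$ and $\cT$ as above, and fix $a,u\in F^\times$ with $a+u=1$. The goal of this section is Theorem \ref{thm:exchange}. We prove it by fibring the two quadrics over a common base, with isomorphic quadrics as generic fibres.

\subsection{A pencil of forms}

On $E\oplus E$, consider the forms
\[
\Phi_t(x,y)=\pi(x)+2t\,x\cdot y+u\pi(y).
\]
Completing the square gives
\begin{equation}\label{eq:pencil}
\Phi_0\simeq\pi\otimes\qf{1,u},\qquad
\Phi_u\simeq\pi\otimes\qf{1,au},\qquad
\Phi_1\simeq\pi\otimes\qf{1,-a}.
\end{equation}

\begin{definition}\label{def:admissible}
A form $\sigma$ of dimension at most $\ell-3$ is \emph{$(\pi,u)$-admissible} if $\sigma\simeq\Phi_0|_S$ for a subspace $S\subset E\oplus E$ on which $(x,y)\mapsto x\cdot y$ vanishes and $(x,y)\mapsto\pi(x)$ is non-degenerate. We allow $S=0$.
\end{definition}

All the forms $\Phi_t$ restrict to $\sigma$ on such a subspace.

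\begin{theorem}\label{thm:exchange}
Let $\sigma$ be $(\pi,u)$-admissible, and let $\tau\neq0$ satisfy $\sigma\perp-\tau\subset\pi\otimes\qf{1,-a}$. For every form $\psi$, possibly zero, there are decompositions
\[
\pi\otimes(\qf{1,u}\perp\psi)\simeq\sigma\perp\chi,\qquad
\pi\otimes(\qf{1,au}\perp a\psi)\simeq\sigma\perp\chi',
\]
and $X_{\chi\perp\tau}\sim X_{\chi'\perp\tau}$.
\end{theorem}

\subsection{The construction}

\begin{proof}[Proof of Theorem \ref{thm:exchange}]
Let $S$ be as in Definition \ref{def:admissible}, let $c=\dim S$, and write $\psi=\qf{c_1,\dots,c_g}$. On $V=(E\oplus E)\oplus E^g$, put
\[
\Phi=\Phi_0\perp(\pi\otimes\psi),\qquad\Phi'=\Phi_u\perp(\pi\otimes a\psi).
\]
Let $W$ and $W'$ be the orthogonal complements of $S$ for $\Phi$ and $\Phi'$. By \eqref{eq:pencil}, the decompositions hold with $\chi=\Phi|_W$ and $\chi'=\Phi'|_{W'}$.

Set the first variable of $\tau$ equal to $1$, adjoin its other variables to $F$, and let $d$ be the resulting value of $\tau$. We keep the name $F$ for the enlarged field. It suffices to show that the affine quadrics
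\[
Z=\{z\in W\mid\Phi(z)=-d\},\qquad Z'=\{z\in W'\mid\Phi'(z)=-d\}
\]
are birational over $F$. Let $W_1\subset E\oplus E$ be the orthogonal complement of $S$ for $\Phi_1$, and put
\[
\Sigma=\{\varepsilon\in W_1\mid\Phi_1(\varepsilon)=-d\}.
\]
The assumption on $\tau$ and Witt cancellation give $\Sigma(F)\neq\emptyset$. Hence $\Sigma(F)$ is Zariski dense in $\Sigma$.

\smallskip
\textit{Step 1. Two families of linear spaces.}
Let $B=\cT^{g+1}$. For $b=(T,T_1,\dots,T_g)\in B$ and $\eta\in E$, put
\begin{align*}
L_b\eta&=(\eta,\ T\eta,\ T_1\eta,\dots,T_g\eta),\\
L'_b\eta&=\bigl((1+uT^*)\eta,\ -(1+T^*)\eta,\ T_1\eta,\dots,T_g\eta\bigr).
\end{align*}
Both formulas define birational morphisms $B\times E\to V$. The first is \eqref{eq:sweep}. For the second, the linear automorphism $(x,y)\mapsto(x+uy,-y)$ takes the first two components to $(a\eta,(1+T^*)\eta)$, and Proposition \ref{prop:family}(2) applies.

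Let $K=F(B)$, and let $L$ and $L'$ be the maps at the generic point of $B$. Put
\[
\lambda=1+u\Nm(T)+\sum c_i\Nm(T_i),\qquad\mu=\lambda+u\tr(T).
\]
These elements of $K$ are non-zero, as both take the value $1$ at $b=0$. For $\xi=(x,y)\in E\oplus E$, expanding and using $a+u=1$ gives
\begin{equation}\label{eq:products}
\begin{aligned}
\Phi(L\eta)&=\lambda\pi(\eta),&\qquad b_\Phi(\xi,L\eta)&=(x+uT^*y)\cdot\eta,\\
\Phi'(L'\eta)&=a\mu\pi(\eta),&\qquad b_{\Phi'}(\xi,L'\eta)&=a(x-uTy)\cdot\eta.
\end{aligned}
\end{equation}
The pairings on the right define two linear maps $E_K\to S_K^\vee$. Both are surjective, and $\pi$ is non-degenerate on their kernels. Indeed, these are open conditions, and they hold at $b=0$ by admissibility.

It follows that for every point $\varepsilon$ of $\Sigma_K$, the varieties
\[
Y_\varepsilon=\{\eta\mid\varepsilon+L\eta\in Z\},\qquad
Y'_\varepsilon=\{\eta\mid\varepsilon+L'\eta\in Z'\}
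\]
are quadrics in affine spaces of dimension $\ell-c\geq3$, with non-degenerate quadratic parts. In particular, they are geometrically integral.

\smallskip
\textit{Step 2. For general $\varepsilon\in\Sigma(F)$, we have $F(Z)\simeq K(Y_\varepsilon)$ and $F(Z')\simeq K(Y'_\varepsilon)$.}
We first show that $W+W_1=V$. A linear form vanishing on $W$ is $b_\Phi(s,-)$ for some $s\in S$. If it also vanishes on $W_1$, then its restriction to $E\oplus E$ is $b_{\Phi_1}(s_1,-)$ for some $s_1\in S$. Restricting to $S$ gives $s=s_1$. Thus $s$ is in the radical of the non-degenerate form $\Phi_1-\Phi_0$, so $s=0$.

Therefore $D=W\cap W_1$ has dimension $2\ell-2c\geq2$. Over $\overline F$, the points of $Z$ span $W$ and those of $\Sigma$ span $W_1$. We can thus choose $z\in Z$ and $\varepsilon\in\Sigma$ such that $b_\Phi(z,-)$ and $b_{\Phi_1}(\varepsilon,-)$ are linearly independent on $D$. The tangent spaces at these points span $V$. Hence
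\[
Z\times\Sigma\longrightarrow V,\qquad(z,\varepsilon)\longmapsto z-\varepsilon
\]
is dominant.

Let $\mathcal Y\subset\Sigma_K\times E_K$ be the total space of the $Y_\varepsilon$. It is a hypersurface in an affine bundle over $\Sigma_K$, with irreducible fibres of constant dimension, so it is irreducible. It dominates $E_K$, by the preceding paragraph and Step 1. Hence, for general $\varepsilon\in\Sigma(F)$, the closure of $Y_\varepsilon$ in $B\times E$ meets the open set on which $(b,\eta)\mapsto\varepsilon+L_b\eta$ is an open immersion. This closure has dimension $\dim V-c-1=\dim Z$, so it maps birationally onto $Z$.

The same argument applies to $Z'$, since $\Phi_1-\Phi_u$ is also non-degenerate. We fix $\varepsilon\in\Sigma(F)$ which works for both.

\smallskip
\textit{Step 3. The quadrics $Y_\varepsilon$ and $Y'_\varepsilon$ are birational over $K$.}
On $(S_K\oplus K\varepsilon)\oplus E_K$, consider the possibly degenerate forms
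\[
f(\xi,\eta)=\Phi(\xi+L\eta)-\Phi_1(\xi),\qquad
f'(\xi,\eta)=\Phi'(\xi+L'\eta)-\Phi_1(\xi).
\]
Write $\xi=(x,y)$ and $\zeta=\eta-y$. Using \eqref{eq:products} and the identity $\mu-uT=\lambda+uT^*$, we find
\begin{align*}
f&=\lambda\pi(\zeta)+2\zeta\cdot\bigl(x+(\lambda+uT^*)y\bigr)+\mu\pi(y),\\
a^{-1}f'&=\mu\pi(\zeta)+2\zeta\cdot\bigl(x+(\lambda+uT^*)y\bigr)+\lambda\pi(y).
\end{align*}
The substitution $\zeta\mapsto(\lambda/\mu)\zeta$ turns $f'$ into $(a\lambda/\mu)f$. So $f$ and $f'$ are similar.

The subspace $\{(s,0)\mid s\in S_K\}$, in the coordinates $(\xi,\eta)$, is totally isotropic for both forms. It meets their radicals trivially, by the surjectivity in Step 1. Hence $f$ and $f'$ are sums of $c$ hyperbolic planes and the forms $f_0$ and $f'_0$ induced on the respective quotients $S_K^\perp/S_K$. By Witt cancellation, $f_0$ and $f'_0$ are similar.

Since $\varepsilon\in\Sigma$, the form $f_0$ is
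\[
\Phi(t\varepsilon+L\eta)+dt^2\qquad\text{on}\qquad\{(t,\eta)\mid t\varepsilon+L\eta\in W_K\}.
\]
It defines the projective closure of $Y_\varepsilon$. Likewise, $f'_0$ defines the projective closure of $Y'_\varepsilon$. These closures are therefore isomorphic over $K$, and Step 2 gives $Z\sim Z'$.
\end{proof}

\section{Changing signatures over number fields}

From now on, $F$ is a number field. In this section, we express the hypotheses of Corollary \ref{cor:neighbours} and Theorem \ref{thm:exchange} in terms of the numbers $N_v$. The letter $\ell$ always denotes a power of $2$, and
\[
\dist x\ell=\text{the distance from $x$ to }2\ell\bZ.
\]
We fix an anisotropic form $q$ of dimension $n\geq3$. By (H1), $N_v(q)=n$ for some $v$.

\subsection{Reduced forms}

\begin{lemma}\label{lem:complete}
Let $\ell\geq2$ and $0\leq b<\ell$. Assume that $2\ell$ divides $n+b$, and that $\dist{N_v(q)}\ell\leq b$ for all $v$. Then $q$ has codimension $b$ in a multiple $\varphi$ of an $\ell$-dimensional Pfister form, where $\varphi$ has trivial discriminant and $2\ell$ divides every $N_v(\varphi)$.
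\end{lemma}

\begin{proof}
Suppose $\ell\geq4$. Choose a diagonal form $\psi$ of even dimension $(n+b)/\ell$ such that, at each real place, the signatures of $q$ and $\varphi=\ell\qf1\otimes\psi$ differ by at most $b$. Then $q$ embeds in $\varphi$ at the infinite places. At a finite place, $\varphi\in I^3$ is hyperbolic, and $N_v(q)=\dist{N_v(q)}\ell\leq b$. So $q$ embeds there too, and (H1) applies.

Suppose $\ell=2$. Put $\varphi=q$ if $b=0$, and $\varphi=q\perp\qf{\det q}$ if $b=1$. The dimension of $\varphi$ is divisible by $4$, and its discriminant is trivial; for $b=0$ this is checked locally. Thus $4$ divides every $N_v(\varphi)$.

Choose a non-square $\delta$ which remains a non-square at the finitely many places where $\varphi$ is not hyperbolic. Over $F(\sqrt\delta)$, the form $\varphi$ is hyperbolic at every place, hence hyperbolic. Its anisotropic part is therefore a multiple of $\qf{1,-\delta}$. This part has dimension divisible by $4$, because the discriminant is trivial. So the Witt index of $\varphi$ is even, and $\varphi$ itself is a multiple of $\qf{1,-\delta}$.
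\end{proof}

Let $h$ be the largest power of $2$ dividing $n-1$. Let $M_v(q)$ be the multiple of $2h$ nearest to $N_v(q)$. Since $N_v(q)\equiv n\pmod2$, we have
\begin{equation}\label{eq:round}
|M_v(q)-N_v(q)|\leq h-1.
\end{equation}
If $h=1$, put $\widehat q=q$. Otherwise, let $\widehat q$ be a form given by Lemma \ref{lem:complete} with $\ell=h$ and $b=h-1$. In both cases,
\begin{equation}\label{eq:hat}
\dim\widehat q=n-1+h,\qquad N_v(\widehat q)=M_v(q).
\end{equation}
By Corollary \ref{cor:neighbours}, all $n$-dimensional subforms of $\widehat q$ define quadrics birational to $X_q$.

For $\ell\geq2h$, put
\[
\beta_\ell(q)=\max_v\dist{M_v(q)}\ell.
\]
This is a multiple of $2h$. By \eqref{eq:round}, the numbers $\dist{M_v(q)}\ell$ and $\dist{N_v(q)}\ell$ lie strictly on the same side of any odd multiple of $h$.

\begin{definition}
The form $q$ is \emph{reduced} if there is no pair $(\ell,b)$ with $b\leq\ell-2$ satisfying the assumptions of Lemma \ref{lem:complete}.
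\end{definition}

\begin{lemma}\label{lem:reduced}
\leavevmode
\begin{enumerate}
\item If $q$ is not reduced, then $X_q\sim X_{q_0}\times\bP^i$ for some $i\geq1$ and some subform $q_0$ of dimension at least $3$.
\item If $q$ is reduced, then $\dist{n-1}\ell<\beta_\ell(q)$ for all $\ell\geq2h$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{lem:complete} and Corollary \ref{cor:neighbours}, with $q_0$ of codimension $\ell-1-b$ in $q$. Note that $\dim q_0\geq\ell+1\geq3$.

For (2), the number $x=\dist{n-1}\ell$ is an odd multiple of $h$, so $x<\ell$ and $x\neq\beta_\ell(q)$. Suppose $x>\beta_\ell(q)$. Then $\dist{N_v(q)}\ell\leq x-1$ for all $v$. In particular $\dist n\ell\leq x-1$, which forces $n\equiv-(x-1)\pmod{2\ell}$. The pair $(\ell,x-1)$ then shows that $q$ is not reduced.
\end{proof}

\subsection{Admissible forms}

\begin{lemma}\label{lem:admissible}
Assume that $F$ has a real place. Let $\pi=\ell\qf1$ with $\ell\geq4$, and let $u\in F^\times$. Let $\sigma$ be a form of dimension $c\leq\ell-3$ which is positive definite at every real place where $u>0$. Then $\sigma$ is $(\pi,u)$-admissible.
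\end{lemma}

\begin{proof}
Since $\pi$ is anisotropic, the non-degeneracy condition in Definition \ref{def:admissible} only asks that the first projection be injective on $S$. In particular, subforms of admissible forms are admissible. Adding $\qf1$ if $c$ is even, we may assume $c=2k+1\leq\ell-3$.

At each real place, choose an orthogonal basis in which the last $2k$ vectors come in pairs whose values have the same sign. Approximate these bases by a basis over $F$ and orthogonalise it. This gives
\[
\sigma\simeq\qf{s_0}\perp s_1\qf{1,\delta_1}\perp\dots\perp s_k\qf{1,\delta_k},
\]
with all $\delta_i$ totally positive. Choose $t_i\in F$ such that $1+u\delta_it_i^2$ has the sign of $s_i$ at each real place. This is possible because $s_i>0$ wherever $u>0$. Then $\gamma_i=s_i/(1+u\delta_it_i^2)$ is totally positive. By (H1) and (H2),
\[
\pi\simeq\gamma_1\qf{1,\delta_1}\perp\dots\perp\gamma_k\qf{1,\delta_k}\perp r_1\perp r_2,
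\]
where $r_1,r_2$ are non-zero forms of total dimension at least $4$.

Let $e_i,f_i$ be the given basis of the $i$-th plane. Define a skew-adjoint operator on this plane by $J_ie_i=t_if_i$ and $J_if_i=-t_i\delta_ie_i$. On its graph, $x\cdot y$ vanishes, and $\Phi_0$ restricts to $s_i\qf{1,\delta_i}$.

By (H1) and (H2) again, the equation $r_1(x_0)+ur_2(y_0)=s_0$ has a solution over $F$. Its solutions are then Zariski dense, so we may take $x_0\neq0$. The vector $(x_0,y_0)$ and the graphs of the $J_i$ span the required subspace $S$.
\end{proof}

\subsection{Lowering one signature}

\begin{proposition}\label{prop:lower}
Let $\ell\geq2h$, and let $\beta$ be a multiple of $2h$ such that
\[
\dist{n-1}\ell<\beta<\ell,\qquad\beta_\ell(q)\leq\beta.
\]
Let $v$ be a real place with $M_v(q)\equiv-\beta\pmod{2\ell}$. Then there is a form $\tilde q$ of dimension $n$ such that $X_{\tilde q}\sim X_q$,
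\[
M_v(\tilde q)=M_v(q)-2(\ell-\beta),
\]
and $M_w(\tilde q)=M_w(q)$ at all other real places $w$.
\end{proposition}

\begin{proof}
Note that $2h\leq\beta\leq\ell-2h$, so $\ell\geq4$. After scaling $q$ and $\widehat q$, we may assume that $\widehat q$ has signature $M_w=M_w(q)$ at each real place $w$.

Let $m=n-1+h$. Since $m=M_w(q)$ at a place where $q$ is anisotropic, we have $\dist m\ell\leq\beta$. We can therefore write
\[
m=2\ell g+e-c,\qquad e+c=\beta,
\]
where $e,c$ are non-negative multiples of $h$. If $e=0$, then $\dist{n-1}\ell=\beta+h$, contrary to our assumption. Hence $e\geq h$ and $c\leq\ell-3$.

For real $w$, let $s_w$ be the integer with $|M_w-2\ell s_w|\leq\beta$. Then $0\leq s_w\leq g$. Moreover $M_v=2\ell s_v-\beta$, so $s_v\geq1$. Let $\Omega$ consist of $v$ and the real places with $s_w=g$. Choose $u\in F$ with
\[
u>1\ \text{ at }v,\qquad0<u<1\ \text{ on }\Omega\setminus\{v\},\qquad u<0\ \text{ at the other real places}.
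\]
Then $a=1-u$ is negative at $v$ and positive at the other real places. Choose $\psi$ of dimension $2g-2$ such that $\qf{1,u}\perp\psi$ has signature $2s_w$ at each real $w$. Put
\[
\pi=\ell\qf1,\qquad\Phi=\pi\otimes(\qf{1,u}\perp\psi),\qquad\Phi'=\pi\otimes(\qf{1,au}\perp a\psi).
\]

The anisotropic part of $\Phi\perp-\widehat q$ has dimension at most $\beta$ at every place. At real places this holds by construction. At finite places, $\Phi$ is hyperbolic and $M_w(q)=\dist{M_w(q)}\ell\leq\beta$. By (H1), $\Phi\perp-\widehat q$ is Witt equivalent to a form $\rho$ of dimension $\beta$.

The form $\rho$ is positive definite at $v$. At the other places of $\Omega$ its signature is at least $2\ell g-m=c-e$, so its positive index is at least $c$. By weak approximation, we can write
\[
\rho\simeq\sigma\perp-\tau,\qquad\dim\sigma=c,\qquad\dim\tau=e,
\]
with $\sigma$ positive definite on $\Omega$. Lemma \ref{lem:admissible} shows that $\sigma$ is $(\pi,u)$-admissible. Furthermore, $\pi\otimes\qf{1,-a}$ is positive definite at $v$ and hyperbolic at every other place. As $\beta\leq\ell$, it contains $\rho$.

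Let $\chi$ and $\chi'$ be as in Theorem \ref{thm:exchange}. Comparing Witt classes and dimensions gives $\widehat q\simeq\chi\perp\tau$. Choose $\tau_0\subset\tau$ of codimension $h-1$; it is non-zero because $e\geq h$. Then $\chi\perp\tau_0$ is an $n$-dimensional subform of $\widehat q$. Applying Theorem \ref{thm:exchange} to $\tau_0$, we get
\[
X_q\sim X_{\chi\perp\tau_0}\sim X_{\tilde q},\qquad\text{where }\tilde q=\chi'\perp\tau_0.
\]

Finally, $\chi'\perp\tau$ is Witt equivalent to $\Phi'\perp-\rho$. Its signature is $M_w$ at real places $w\neq v$, and $-2\ell(s_v-1)-\beta$ at $v$. These numbers are multiples of $2h$, and $\tilde q$ has codimension $h-1$ in $\chi'\perp\tau$. Their absolute values are therefore the numbers $M_w(\tilde q)$.
\end{proof}

\section{The Zariski problem and ruledness}

In this section, we use the upper motive to verify the assumptions of Proposition \ref{prop:lower}, and deduce our main results.

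\subsection{Local decompositions of the upper motive}

Let $q$ be anisotropic of dimension $n\geq3$. Define the \emph{level} of $\bT(i)$ to be $|n-2-2i|+1$. The levels occurring in $M(X_q)_{\overline F}$ are the integers $x$ with $0<x<n$ and $x\not\equiv n\pmod2$, and each occurs exactly twice. Let
\[
\omega(x)\in\{0,1,2\}
\]
be the number of Tate motives of level $x$ in $U(q)_{\overline F}$, counted with multiplicity. By definition, $\omega(n-1)\geq1$.

\begin{lemma}\label{lem:local}
Let $v$ be a place, and let $x$ be a level.
\begin{enumerate}
\item If $\ell\geq2$ and $\ell/2\leq x<\dist{N_v(q)}\ell$, then $\omega(x)=\omega(\ell-x)$. If moreover $x=\ell/2$, then $\omega(x)$ is even.
\item If $\omega(x)\neq0$, then $U(q)_{F_v}$ has a Tate summand of level $x$ if and only if $x>N_v(q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $N_0=N_v(q)$. While $N_j\geq2$, let $\ell_j$ be the least power of $2$ with $\ell_j\geq N_j$, and put $N_{j+1}=\ell_j-N_j$. Over $F_v$, every anisotropic form of dimension at least $2$ is similar to a neighbour of an anisotropic Pfister form. We can therefore apply (M2), and then (M3) repeatedly.

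In the resulting decomposition of $M(X_q)_{F_v}$, the Tate summands are exactly those of level greater than $N_0$. The other summands are twists of Rost motives. There is one for each $j$ and each level $y$ with $N_{j+1}<y<N_j$, and its two Tate motives have levels $y$ and $\ell_j-y$. By (M1), $U(q)_{F_v}$ is isomorphic to a sum of some of these summands. This proves (2).

As long as $N_j>\ell$, we have $N_{j+1}\equiv-N_j\pmod{2\ell}$. So $\dist{N_0}\ell$ is the first term $N_j$ which is at most $\ell$. Under the assumption of (1), we have $\ell_j=\ell$ and $N_{j+1}<x<N_j$. Every summand involving level $x$ or $\ell-x$ then has exactly these two levels, and (1) follows.
\end{proof}

\begin{lemma}\label{lem:tree}
Let $q$ and $q'$ be reduced forms of dimension $n$ with stably birational quadrics; we allow $q'=q$. Put $\beta_\ell=\max(\beta_\ell(q),\beta_\ell(q'))$. Let $x$ be an odd multiple of $h$ with $0<x<n$, such that
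\begin{equation}\label{eq:good}
\dist x\ell<\beta_\ell\qquad\text{for all }\ell\geq2h.
\end{equation}
Then $\omega(x)=2$. Moreover, $\omega(h)=\omega(n-1)=2$.
\end{lemma}

\begin{proof}
By (M1), the two forms have the same function $\omega$. Choose $\ell$ with $\ell/2\leq x<\ell$. Then $\ell\geq2h$, and \eqref{eq:good} shows that $x<\dist{N_v}\ell$ for some place $v$ and one of the two forms. So Lemma \ref{lem:local}(1) applies.

If $x=h$, then $x=\ell/2$, and $\omega(h)$ is even. If $x>h$, then $x'=\ell-x$ is a smaller positive odd multiple of $h$, and $\omega(x')=\omega(x)$. The number $x'$ again satisfies \eqref{eq:good}. Indeed, $\dist{x'}{\ell'}=\dist x{\ell'}$ for $\ell'<\ell$, and $\dist{x'}{\ell'}<\dist x{\ell'}$ for $\ell'\geq\ell$.

By descent, $\omega(x)=\omega(h)$, and this number is even. By Lemma \ref{lem:reduced}(2), this applies to $x=n-1$. Since $\omega(n-1)\geq1$, the common value is $2$.
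\end{proof}

\begin{corollary}\label{cor:dimension}
If $q$ is reduced and $X_{q'}$ is stably birational to $X_q$, then $\dim q'\geq\dim q$.
\end{corollary}

\begin{proof}
Lemma \ref{lem:tree}, applied to $q$ alone, shows that $U(q)\simeq U(q')$ contains $\bT(n-2)$ over $\overline F$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $q$ and $q'$ be forms over a number field, of dimensions $n\geq n'\geq3$. If $X_q$ and $X_{q'}$ are stably birational, then $X_q\sim X_{q'}\times\bP^{n-n'}$.
\end{theorem}

\begin{proof}
Isotropic quadrics are rational, so we may assume that both forms are anisotropic. It suffices to find one variety $Y$ such that each quadric is birational to the product of $Y$ with a projective space. This statement is symmetric in $q$ and $q'$. We prove it by induction on the pair
\[
\Bigl(n+n',\ \sum_{v\text{ real}}\bigl(M_v(q)+M_v(q')\bigr)\Bigr),
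\]
ordered lexicographically. If either form is not reduced, Lemma \ref{lem:reduced}(1) lowers the first entry. So assume both are reduced. Then $n=n'$ by Corollary \ref{cor:dimension}, and we use the notation of Lemma \ref{lem:tree}.

\smallskip
\textit{Case 1. We have $M_v(q)\neq M_v(q')$ at some real place $v$.}

We may assume $M_v(q)>M_v(q')$. Then $x=M_v(q)-h$ is an odd multiple of $h$, and \eqref{eq:round} gives
\[
N_v(q')<x<N_v(q).
\]
As $U(q)\simeq U(q')$, Lemma \ref{lem:local}(2) forces $\omega(x)=0$. By Lemma \ref{lem:tree}, there is an $\ell\geq2h$ with $\dist x\ell\geq\beta_\ell$. Since $\dist x\ell$ is an odd multiple of $h$ and $\beta_\ell$ is an even one, we get
\[
\beta_\ell+h\leq\dist{M_v(q)-h}\ell\leq\dist{M_v(q)}\ell+h\leq\beta_\ell+h.
\]
Equality holds throughout. Hence $\beta_\ell<\ell$ and $M_v(q)\equiv-\beta_\ell\pmod{2\ell}$. Moreover, $\dist{n-1}\ell<\beta_\ell$ by Lemma \ref{lem:reduced}(2).

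Thus Proposition \ref{prop:lower} applies with $\beta=\beta_\ell$. Replacing $q$ by $\tilde q$ preserves the birational class of the quadric and lowers the second entry of our pair.

\smallskip
\textit{Case 2. We have $M_v(q)=M_v(q')$ at every real place.}

We show that $\widehat q$ and $\widehat{q'}$ are similar. Since $\omega(h)=2$, Lemma \ref{lem:local}(2) gives
\begin{equation}\label{eq:finite}
N_v(q)<h\iff N_v(q')<h\qquad\text{for all }v.
\end{equation}

Suppose $h\geq2$. Then $\widehat q$ and $\widehat{q'}$ have trivial discriminant. At a non-real place, $M_v$ is $0$ or $4$, and it is $0$ exactly when $N_v<h$. So $M_v(q)=M_v(q')$ at all places.

Suppose $h=1$. Then \eqref{eq:finite} says that $q$ and $q'$ are hyperbolic at the same places. At almost every place, a form of even dimension is hyperbolic exactly when its discriminant is a square. By Chebotarev's theorem, the two discriminants agree. At a finite place, $N_v=2$ if the discriminant is not a square, and otherwise $N_v$ is $0$ or $4$. So again $M_v(q)=M_v(q')$ at all places.

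In both situations, \eqref{eq:hat} and Lemma \ref{lem:similar} show that $\widehat q$ and $\widehat{q'}$ are similar. Hence $q'$ is similar to an $n$-dimensional subform of $\widehat q$, and $X_{q'}\sim X_q$.
\end{proof}

\subsection{Application to Totaro's conjecture}

\begin{corollary}\label{cor:ruled}
Let $q$ be an anisotropic form of dimension at least $3$ over a number field, with first Witt index $i$. Then $X_q\sim X_{q_0}\times\bP^{i-1}$ for every subform $q_0$ of codimension $i-1$. In particular, $X_q$ is ruled if $i>1$.
\end{corollary}

\begin{proof}
Since $2i\leq\dim q$, we have $\dim q_0\geq3$. Over $F(X_q)$, the space of $q_0$ meets a totally isotropic subspace of dimension $i$ non-trivially. Also, $q$ is isotropic over $F(X_{q_0})$. So the two quadrics are stably birational, and Theorem \ref{thm:main} applies.
\end{proof}

We finish with the example from the introduction.

\begin{example}\label{ex:thirty}
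Let $a\in F\setminus\{0,1\}$ and $u=1-a$, and consider
\[
q=17\qf a\perp6\qf1\perp7\qf u,\qquad q'=9\qf a\perp14\qf1\perp7\qf u.
\]
If $F$ has no real place, both quadrics are rational. Otherwise, take
\[
\pi=8\qf1,\qquad\sigma=\qf{1,1,u},\qquad\tau=\qf a,\qquad\psi=\qf{a,a}.
\]
The form $\sigma$ is admissible by Lemma \ref{lem:admissible}, and $\qf{1,1,1-a,-a}\subset\pi\otimes\qf{1,-a}$. Since $\qf{1,au}\simeq\qf{a,u}$, Theorem \ref{thm:exchange} gives $X_q\sim X_{q'}$.

Now suppose that $F$ has three real places at which $a<0$, $0<a<1$ and $a>1$, respectively. The numbers $N_v$ at these places are $(4,30,16)$ for $q$ and $(12,30,16)$ for $q'$. So both forms are anisotropic, and they are not similar. The only pairs $(\ell,b)$ with $b\leq\ell-2$ and $2\ell\mid30+b$ have $b=2$ and $\ell\in\{4,8,16\}$, and the first place excludes these. Hence both forms are reduced, and they have first Witt index $1$ by Corollary \ref{cor:dimension}.
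\end{example}

\end{document}
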